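# Locally analytic decompletion for every $p$-adic Lie extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kedlaya's conjecture that $p$-adic Galois representations descend to the locally analytic vectors of the integral overconvergent period ring, for every infinitely ramified $p$-adic Lie extension. The higher locally analytic vectors vanish in the same generality: integrally, modulo $p$, and on closed annuli. We then show that the field of norms lifts to a Cohen ring with commuting Frobenius and Galois actions if and only if the Galois group has dimension one.

## 0. Introduction

Let $p$ be any prime and $K/\mathbf Q_p$ a finite extension. Put $C=\mathbf C_p$ and $F=C^\flat$, with $v(p)=1$ and $v(x)=v(x^\sharp)$. Let $K_\infty/K$ be a Galois extension whose group $\Gamma$ is a $p$-adic Lie group with infinite inertia subgroup. Put $H=\mathrm{Gal}(\overline K/K_\infty)$, and write $R_\infty=R^H$ for any ring $R$ with a $G_K$-action.

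For $r>0$ let
$$\widetilde{\mathbf A}^{(0,r]}=\Big\{\sum_{k\ge0}p^k[x_k]\in \mathrm W(F):v(x_k)+k/r\to\infty\Big\},\qquad v_r=\min_k\,(v(x_k)+k/r).$$
Let $\widetilde{\mathbf A}^\dagger$ be the union of these rings. For $0<r'\le r$, let $\widetilde{\mathbf B}^{[r',r]}$ be the completion of $\widetilde{\mathbf A}^{(0,r]}[1/p]$ for $\min(v_{r'},v_r)$. A *period ring* will mean one of
$$C,\qquad F,\qquad \widetilde{\mathbf A}^{(0,r]},\qquad \widetilde{\mathbf B}^{[r',r]}.$$

### Previous results

Fontaine [F] proposed extending $(\varphi,\Gamma)$-modules from the cyclotomic tower to other $p$-adic Lie extensions. Kedlaya [Ke, Conjecture 7.12] conjectured that locally analytic vectors extend the Cherbonnier–Colmez overconvergence theorem [CC] to this setting.

- For $R=C$, descent to locally analytic vectors is due to Berger–Colmez [BC16]. A proof that the higher vectors vanish is in Gao–Porat–Poyeton [GPP].
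- For the rational rings, descent (Berger [B16]) and vanishing (Porat [P1]) are known when $K_\infty$ contains an unramified twist of the cyclotomic extension. Higher vectors were expected to appear otherwise [GPP, §1.1]. Derived rational decompletions are studied in [ALRS].
- Porat [P2] proved integral descent under the Tate–Sen axioms, and vanishing when moreover $\mathrm{Lie}\,\Gamma$ is abelian. He applied this to cyclotomic and Lubin–Tate towers.
- Lifts of the field of norms whose Frobenius is a power series were studied by Berger [B14] and Poyeton [Py1]. They essentially come from Lubin–Tate groups. Yuan [Y] proved non-liftability for the false Tate extension of $\mathbf Q_p$, for $p$ odd.

### New results

**Theorem A.** *Let $R$ be a period ring and $W$ a finite free $R_\infty$-module with a continuous semilinear $\Gamma$-action.*

1. *The submodule $W^{\rm la}$ is dense in $W$ and free over $R_\infty^{\rm la}$, and $R_\infty\otimes_{R_\infty^{\rm la}}W^{\rm la}=W$.*
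2. *We have $\mathrm R^i_{\rm la}(W)=0$ for $i\ge1$. More precisely, for each uniform open $\Gamma_0\subset\Gamma$ and every sufficiently small rational $\lambda>0$,*
$$H^i(\Gamma_0,\mathcal C^\lambda(\Gamma_0,W))=0\qquad(i\ge1).$$

The notation is recalled in §1. Put $\mathbf A^{\rm la}=\bigcup_r(\widetilde{\mathbf A}_\infty^{(0,r]})^{\rm la}$. An *étale $(\varphi,\Gamma)$-module* over $\mathbf A^{\rm la}$, or over a $(\varphi,\Gamma)$-stable subring, is a finite free module with commuting semilinear actions of $\varphi$ and $\Gamma$. We require that the matrix of $\varphi$ be invertible, and that $g\mapsto\mathrm{Mat}(g)$ be locally analytic with values in some $\mathrm{GL}_n(\widetilde{\mathbf A}_\infty^{(0,r]})$.

**Theorem B (Kedlaya's conjecture).** *The ring $\mathbf A^{\rm la}$ is a discrete valuation ring with uniformizer $p$ and residue field $F_\infty^{\rm la}$. The functor*
$$T\longmapsto D^{\rm la}(T)=\bigcup_r\big((\widetilde{\mathbf A}^{(0,r]}\otimes T)^H\big)^{\rm la}$$
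*is an equivalence from finite free $\mathbf Z_p$-representations of $G_K$ to étale $(\varphi,\Gamma)$-modules over $\mathbf A^{\rm la}$. Moreover $\widetilde{\mathbf A}^\dagger\otimes_{\mathbf A^{\rm la}} D^{\rm la}(T)=\widetilde{\mathbf A}^\dagger\otimes T$.*

Kedlaya tests local analyticity after inverting $p$. This gives the same vectors, by Amice's theorem and the isometric inclusion $\widetilde{\mathbf A}^{(0,r]}\subset\widetilde{\mathbf B}^{[r,r]}$.

Suppose now that inertia is open in $\Gamma$, and let $E=k((u))\subset F_\infty$ be the field of norms. A *lift* of $E$ is a Cohen ring of $E$ (with uniformizer $p$), together with commuting lifts of $x\mapsto x^p$ and of the $\Gamma$-action.

**Theorem C.** *A lift of $E$ exists if and only if $\dim\Gamma=1$. In that case $u$ has a lift $X\in\widetilde{\mathbf A}^\dagger_\infty$ such that*
$$\mathbf A^\dagger=\Big\{\sum_{n\in\mathbf Z}a_nX^n:a_n\in\mathrm W(k),\ \liminf_{n\to-\infty}v(a_n)/|n|>0\Big\}$$
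*is stable under $\varphi$ and $\Gamma$, and $\mathbf A^{\rm la}=\bigcup_m\varphi^{-m}(\mathbf A^\dagger)$. Finite free $\mathbf Z_p$-representations of $G_K$ are then equivalent to étale $(\varphi,\Gamma)$-modules over $\mathbf A^\dagger$.*

Thus every ramified $\mathbf Z_p$-extension has an overconvergent theory in one variable. The "only if" part does not address ramified coefficients or lifts of a power of Frobenius alone, such as the Lubin–Tate lifts.

**A conflict with the literature.** Theorems B and C contradict the assertion in [Py2] that the anticyclotomic extension has no overconvergent lift and so violates Kedlaya's conjecture. That argument derives from a lift a nonconstant Frobenius-invariant meromorphic function on an annulus, and then excludes this function. In §6 we observe, independently of our proofs, that the Gross–Hopkins period map is a function of this kind. We use no result of [Py2].

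**Method.** As in [Pa, P1], we apply the Tate–Sen method to analytic functions on $\Gamma$. The new step is Proposition 3.2: with coefficients in $C$, their higher Galois cohomology vanishes with a loss of valuation tending to $0$ with $\lambda$. A statement with so small a loss can be read modulo a small power of $p$. To that precision, every period ring is a direct sum of copies of $C$.

## 1. Analytic functions

A *valued module* is a $\mathbf Z_p$-module $M$, complete and separated for an ultrametric valuation $v$, such that for some rational $\delta>0$,
$$v(cm)\ge v(m)+\delta v(c)\qquad(c\in\mathbf Z_p).$$
Write $M^{\ge a}=\{m:v(m)\ge a\}$ and $M^{[a,b)}=M^{\ge a}/M^{\ge b}$. The *shift by $\epsilon$* is the natural map $M^{[a,b)}\to M^{[a-\epsilon,b-\epsilon)}$. An operator *loses at most $\eta$* if it lowers valuations by at most $\eta$. All actions and cochains are continuous.

Let $\Gamma$ be uniform, with ordered basis $g_1,\dots,g_d$. Put $b^\alpha=(g_1-1)^{\alpha_1}\cdots(g_d-1)^{\alpha_d}$. The ring $\Lambda=\mathbf Z_p[[\Gamma]]$ is a Noetherian domain, and consists of the series $\sum c_\alpha b^\alpha$ with $c_\alpha\in\mathbf Z_p$ [DDMS, Chapter 7]. Set
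$$v_\lambda\Big(\sum c_\alpha b^\alpha\Big)=\inf_\alpha\,(v(c_\alpha)+\lambda|\alpha|).$$
Throughout, $\lambda$ is rational. We use the following theorem of Schneider–Teitelbaum [ST, Theorem 4.5].

**(ST)** *For $0<\lambda<1$ and $K'/\mathbf Q_p$ finite, $v_\lambda(xy)=v_\lambda(x)+v_\lambda(y)$ on $\Lambda\otimes K'$.*

Let $D^\lambda$ be the completion of $\Lambda[1/p]$ for $v_\lambda$. We have $v_\lambda(g-1)\ge\lambda$, and $v_\lambda(g-1)\to\infty$ as $g\to1$. The anti-involution $g\mapsto g^{-1}$ is an isometry.

For $0\le\lambda<\delta$, let $\mathcal C^\lambda(M)=\mathcal C^\lambda(\Gamma,M)$ consist of the functions
$$f(g_1^{x_1}\cdots g_d^{x_d})=\sum_\alpha a_\alpha(f)\binom{x}{\alpha},\qquad v(a_\alpha(f))-\lambda|\alpha|\to\infty.$$
Its valuation is $v_\lambda(f)=\min_\alpha(v(a_\alpha(f))-\lambda|\alpha|)$. By Mahler's theorem, $\mathcal C^0(M)$ is the space of continuous functions. If $M$ is a ring with submultiplicative valuation, so is $\mathcal C^\lambda(M)$. Directly from the definition,
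$$v_{t\lambda}(f)\ge(1-t)v_0(f)+t\,v_\lambda(f)\qquad(0\le t\le1).\tag{1.1}$$

The coefficient $a_\alpha(f)$ is the integral of $f$ against $b^\alpha$. Write $g^{-1}b^\alpha=\sum_\beta c_{\alpha\beta}(g)b^\beta$. Left translation $(\ell_gf)(x)=f(g^{-1}x)$ then satisfies
$$a_\alpha(\ell_gf)=\sum_\beta c_{\alpha\beta}(g)a_\beta(f),\qquad v(c_{\alpha\beta}(g))\ge\max(0,|\alpha|-|\beta|).\tag{1.2}$$
The bound follows from (ST) by letting $\lambda\to1$. Hence $\ell_g$ is an isometry of $\mathcal C^\lambda(M)$. The action is continuous, by (ST) at $\lambda/\delta$. Also by (ST), it makes $\mathcal C^\lambda(\mathbf Q_p)$ a $D^\lambda$-module with $v_\lambda(\mu f)\ge v_\lambda(\mu)+v_\lambda(f)$.

If a group $G$ acts on $M$ and $\rho:G\to\Gamma$ is a homomorphism, we let $G$ act on $\mathcal C^\lambda(M)$ by
$$(g*f)(x)=g\big(f(\rho(g)^{-1}x)\big).$$
For $G=\Gamma$ the invariants are orbit maps, so they form a submodule $M^\lambda\subset M$. For a general compact $p$-adic Lie group, following [P2], put
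$$\mathrm R^i_{\rm la}(M)=\varinjlim_{\Gamma_0,\ \lambda\to0}H^i(\Gamma_0,\mathcal C^\lambda(\Gamma_0,M)),\qquad M^{\rm la}=\mathrm R^0_{\rm la}(M).$$
Our $\lambda$ is the $p^\lambda$ of [P2]. We use two facts from [P2, §2.2].

**(LA)** *The inverse of a locally analytic unit is locally analytic. If a semilinear $R$-module has a finite basis $(e_i)$ of locally analytic vectors, then its locally analytic vectors are $\bigoplus R^{\rm la}e_i$.*

## 2. Tate–Sen theory with small constants

In §§2–3 assume $\mu_{2p}\subset K$. Let $\chi$ be the cyclotomic character and $H_c$ its kernel. Let $\gamma$ generate $\Gamma_c=G_K/H_c\cong\mathbf Z_p$. Put $L_n=K(\mu_{p^n})$ and $L=C^{H_c}$. We use Tate's results [T, §3].

**(T)** *The valuation of the different of $L_n/\mathbf Q_p(\mu_{p^n})$ tends to $0$. For every $\eta>0$ and every open normal $H'\subset H_c$, there is $\xi\in C^{H'}$ with $\mathrm{Tr}_{H_c/H'}\xi=1$ and $v(\xi)\ge-\eta$.*

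**Lemma 2.1.** *Let $\eta>0$. For all large $n$ there is an equivariant $L_n$-linear projection $\mathrm{pr}_n:L\to L_n$ losing at most $\eta$. On its kernel $L_n^\perp$, the operator $\gamma-1$ has an inverse losing at most $\eta$.*

*Proof.* Put $Q_n=\mathbf Q_p(\mu_{p^n})$ and $e_n=v(\zeta_{p^n}-1)$. Let $Q$ be the completion of $\bigcup Q_n$. The decomposition
$$\mathbf Z_p[\mu_{p^\infty}]=\mathcal O_{Q_n}\oplus\bigoplus_{m>n}\ \bigoplus_{0<i<p}\mathcal O_{Q_{m-1}}\zeta_{p^m}^i$$
writes $Q$ as a completed direct sum. The projections are $Q_n$-linear and preserve integrality, so they lose at most $e_n$.

Let $\gamma_0$ satisfy $k=v(\chi(\gamma_0)-1)\ge2$, and let $m>n>k$. Evaluating on the uniformizer $\zeta_{p^{m-1}}-1$ shows that
$$v(\gamma_0y/y-1)\ge(p^k-1)e_{m-1}\qquad(y\in Q_{m-1}^\times).$$
For $\zeta=\zeta_{p^m}^i$ we have $v(\gamma_0\zeta/\zeta-1)=p^{k-1}e_{m-1}$, which is smaller. So $\gamma_0-1$ is a bijection of $Q_{m-1}\zeta$ raising valuations by exactly $p^{k-1}e_{m-1}$. Its inverse on the complement of $Q_n$ therefore loses at most $(1+p^{k-1})e_n$, which tends to $0$.

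Choose $n_0\ge2$ such that $L=L_{n_0}\otimes_{Q_{n_0}}Q$ and the different of $L_{n_0}/Q_{n_0}$ has valuation at most $\eta/2$. The coordinate maps $L\to Q$ for an integral basis of $L_{n_0}/Q_{n_0}$ lose at most $\eta/2$. Take $\gamma_0=\gamma^N$ fixing $L_{n_0}$, and extend the preceding operators $L_{n_0}$-linearly. Finally use
$$(\gamma-1)^{-1}=(1+\gamma+\dots+\gamma^{N-1})(\gamma_0-1)^{-1}.\qquad\square$$

Let $A$ be a possibly noncommutative $\mathbf Q_p$-Banach algebra, with $v(1)=0$ and a submultiplicative valuation with discrete values. It has an orthogonal basis. The operators above therefore extend coefficientwise, with the same bounds, to $A_L=A\widehat\otimes L\subset A_C=A\widehat\otimes C$. The next lemma is the usual Tate–Sen argument [S, BC08]. Its constants do not depend on $A$.

**Lemma 2.2.** *Let $\kappa>0$, and let $n$ satisfy Lemma 2.1 for $\eta=\kappa/10$. Let $U:G_K\to A_C^\times$ be a cocycle with $v(U_g-1)\ge\kappa$ for all $g$. There is $B\in A_C$ with $v(B-1)\ge\kappa/2$ such that $B^{-1}U_gg(B)$ is trivial on $H_c$ and has values in $A\otimes L_n$.*

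*Proof.* Suppose $v(U_h-1)\ge a\ge\kappa$ on $H_c$. Choose an open normal $H'\subset H_c$ on which $v(U_h-1)\ge a+2\eta$, and choose $\xi$ as in (T). Put $B=\sum_hh(\xi)U_h$, summing over representatives of $H_c/H'$. Then $v(B-1)\ge a-\eta$. The cocycle relation gives $v(U_gg(B)-B)\ge a+\eta$ for $g\in H_c$.

Iterating, we make $U$ trivial on $H_c$ using an element of $1+A_C^{\ge9\eta}$. It then has values in $A_L$.

Put $Y=(1-\mathrm{pr}_n)U_\gamma$. Suppose that $v(U_\gamma-1)\ge7\eta$ and $v(Y)\ge b\ge8\eta$, as holds initially. Let $Z=(1-\gamma)^{-1}Y$, so that $v(Z)\ge b-\eta$. Then
$$(1+Z)^{-1}U_\gamma\,\gamma(1+Z)\equiv U_\gamma-Y\pmod{A_L^{\ge b+6\eta}}.$$
So the hypotheses persist with $b+5\eta$ in place of $b$. The product of the successive factors $1+Z$ converges in $1+A_L^{\ge7\eta}$. In the limit, $U_\gamma\in A\otimes L_n$. $\square$

### The Sen operator

Any cocycle $U:G_K\to A_C^\times$ satisfies the hypothesis of Lemma 2.2 on an open subgroup. On a smaller open subgroup, the resulting cocycle is a homomorphism factoring through $\chi$. Hence there are a finite extension $K'/K$, an element $B\in A_C^\times$ and an element $\theta\in A\otimes K'$ with
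$$B^{-1}U_gg(B)=\exp(\theta\log\chi(g))\qquad(g\in G_{K'}).$$
Put $\Theta(U)=B\theta B^{-1}$.

This does not depend on the choices. Given two choices, enlarge $K'$ so that both exponentials $e_i(g)$ satisfy $v(e_i(g)-1)\ge1$. The element $Z=B_1^{-1}B_2$ satisfies $g(Z)=e_1(g)^{-1}Ze_2(g)$. Apply Lemma 2.1 to $K'$ with $\eta=1/2$. The element $Y=(1-\mathrm{pr}_n)Z$ satisfies the same equation, so $v(Y)\ge v(Y)+1/2$ and $Y=0$. Thus an open subgroup fixes $Z$, and $\theta_1Z=Z\theta_2$.

It follows that $\Theta$ commutes with continuous algebra homomorphisms, and that
$$\Theta\big(g\mapsto x^{-1}U_gg(x)\big)=x^{-1}\Theta(U)x.$$
For a finite-dimensional representation, it is the classical Sen operator. Finally,
$$v(U_g-1)\ge\kappa\text{ for all }g\in G_K\quad\Longrightarrow\quad v(\Theta(U))\ge-c(K,\kappa),\tag{2.1}$$
where the constant is independent of $A$ and $U$. Indeed, let $U'$ be the cocycle given by Lemma 2.2, and let $\gamma'$ generate $G_{L_n}/H_c$. Then $\theta=\log U'_{\gamma'}/\log\chi(\gamma')$ and $v(U'_{\gamma'}-1)\ge\kappa/2$.

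## 3. Almost vanishing with coefficients in $C$

Let $\Gamma$ be uniform. Let $\rho:G_K\to\Gamma$ be a continuous homomorphism under which inertia has infinite image. It need not be surjective.

The continuous $C$-linear dual of $\mathcal C^\lambda(C)$ consists of the series $x=\sum c_\alpha b^\alpha$ with $c_\alpha\in C$ and $v_\lambda(x)>-\infty$. Its operator valuation is $v_\lambda$. The dual action is $g*x=\rho(g)g(x)$, where $g(x)$ denotes the action on coefficients. We first show that this dual has no approximately invariant vectors.

**Proposition 3.1.** *Let $\epsilon>0$. For all sufficiently small $\lambda>0$, no nonzero $x$ in this dual satisfies*
$$v_\lambda(g*x-x)\ge v_\lambda(x)+\epsilon\quad\text{for all }g\in G_K.$$

*Proof.* Suppose such an $x$ exists for arbitrarily small $\lambda$. As $\lambda'$ decreases to $\lambda$, the number $v_{\lambda'}(x)$ decreases to $v_\lambda(x)$. So after increasing $\lambda$ slightly and halving $\epsilon$, we may assume $x\in D^\lambda_C$. By density we may then assume $x\in\Lambda\otimes K'$ for some finite $K'/\mathbf Q_p$.

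Let $\mathcal Q$ be the skew field of fractions of $\Lambda$. By (ST), $v_\lambda$ extends to a discrete valuation on $\mathcal Q$. Let $A$ be the completion. Then $D^\lambda_C\subset A_C$ isometrically.

Every element of $\mathcal Q\otimes K'$ can be written both as $ys^{-1}$ and as $s'^{-1}y'$, with $y,y'\in\Lambda\otimes K'$ and $s,s'\in\Lambda$. Multiplication by $s\in\mathcal Q^\times$ on either side adds $v_\lambda(s)$ to the tensor product valuation, as one sees using an orthogonal basis of $K'$. By (ST), that valuation is therefore multiplicative on $\mathcal Q\otimes K'$. So this ring is a domain of finite dimension over $\mathcal Q$, hence a skew field. In particular $x\in A_C^\times$ and $v_\lambda(x^{-1})=-v_\lambda(x)$.

The cocycle $U_g=x^{-1}\rho(g)g(x)$ satisfies $v_\lambda(U_g-1)\ge\epsilon$. By (2.1),
$$v_\lambda(\Theta(\rho))\ge-c,\qquad c=c(K,\epsilon).$$

By functoriality, $\Theta(\rho)$ lies in $D^\lambda_C$, and its expansion $\sum\theta_\alpha b^\alpha$ is independent of $\lambda$. Letting $\lambda\to0$ gives $v(\theta_\alpha)\ge-c$ for all $\alpha$. Thus $\Theta(\rho)$ is a bounded $C$-valued measure on $\Gamma$.

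Every finite-dimensional continuous $\mathbf Q_p$-representation $V$ of $\Gamma$ extends to $D^\lambda$ for small $\lambda$, because the $g_i-1$ are nilpotent modulo $p$ on a stable lattice. The image of $\Theta(\rho)$ is the Sen operator of $V$.

For $V=\mathbf Q_p[\Gamma/\Gamma']$ with $\Gamma'$ open and normal, that operator is zero. So the measure vanishes on every open coset, and $\Theta(\rho)=0$.

Now take $V$ faithful, which is possible by [DDMS, Chapter 7]. Its Sen operator vanishes. By Sen's theorem [S], inertia acts on $V$ through a finite quotient. This is a contradiction. $\square$

**Proposition 3.2.** *Let $\epsilon>0$. For all sufficiently small $\lambda>0$, the module $N=\mathcal C^\lambda(C)$ has the following property. For all $i\ge1$ and $a<b$, the shift*
$$H^i(G_K,N^{[a,b)})\to H^i(G_K,N^{[a-\epsilon,b-\epsilon)})$$
*is zero.*

*Proof.* Take $\lambda$ satisfying Proposition 3.1 for $\epsilon/2$, and put $\eta=\min(\lambda,\epsilon)/10$. Choose $n$ so that Lemma 2.1 holds for $\eta$ and a uniformizer of $L_n$ has valuation at most $\eta$. Write $v=v_\lambda$ and $P=\mathcal C^\lambda(\mathbf Q_p)$, so that $N=P\widehat\otimes C$.

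Apply Lemma 2.2 to $\rho:G_K\to(D^\lambda)^\times$ with $\kappa=\lambda$. The resulting $B$ acts on $N$ by a $C$-linear isometry. We may therefore replace the action by $f\mapsto U_gg(f)$, where $U$ is trivial on $H_c$ and
$$U_\gamma\in D^\lambda\otimes L_n,\qquad v(U_\gamma-1)\ge\lambda/2.$$
Proposition 3.1 still holds for this action. The operator $\Delta=U_\gamma\gamma-1$ preserves both summands of
$$P_L=P_n\oplus(P\widehat\otimes L_n^\perp),\qquad P_n=P\otimes L_n.$$

*Step 1: the second summand.* We have $\Delta=(\gamma-1)+(U_\gamma-1)\gamma$ and $\eta<\lambda/2$. A geometric series inverts $\Delta$ on $P\widehat\otimes L_n^\perp$, with loss at most $\eta$.

*Step 2: the first summand.* Put $\epsilon'=\epsilon/2+\eta$. We claim that $P_n^{\ge a}\subset\Delta(P_n^{\ge a-\epsilon'})$ for all $a$. By successive approximation, it suffices to show that $P_n^{\ge a}$ lies in the open lattice
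$$\mathcal L=\Delta(P_n^{\ge a-\epsilon'})+P_n^{\ge a+1}.$$
If it does not, Hahn–Banach gives a continuous $\mathbf Q_p$-linear form $\ell$ on $P_n$ with $\ell(\mathcal L)\subset\mathbf Z_p$ and $\ell(P_n^{\ge a})\not\subset\mathbf Z_p$.

Write $\ell=\mathrm{Tr}_{L_n/\mathbf Q_p}\circ x$ with $x$ linear over $L_n$. Let $\mathfrak d$ be the valuation of the different of $L_n/\mathbf Q_p$. The second condition on $\ell$ gives
$$v(x)<-\mathfrak d-a.$$
Next, $\ell\circ\Delta=\mathrm{Tr}\circ y$, where $y=\gamma^{-1}\circ x\circ U_\gamma\gamma-x$ is $L_n$-linear. The first condition gives $v(y(f))\ge-\mathfrak d$ for $f\in P_n^{\ge a-\epsilon'}$. Scaling $f$ by powers of a uniformizer, we obtain
$$v(y)\ge-\mathfrak d-a+\epsilon'-\eta>v(x)+\epsilon/2.$$

Extend $x$ and $y$ linearly to $N$, which preserves their valuations. Then $x$ is fixed by $H_c$, and $y=\gamma^{-1}*x-x$. The elements $g$ with $v(g*x-x)\ge v(x)+\epsilon/2$ form a closed subgroup. It contains $H_c$ and a lift of $\gamma$, so it is $G_K$. This contradicts Proposition 3.1 and proves the claim.

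Steps 1 and 2 show that $\Delta f'=f$ is always solvable in $P_L$, with loss at most $\epsilon/2+2\eta$.

*Step 3: cohomology.* A cocycle of $H_c$ in the discrete module $N^{[a,b)}$ factors through a finite quotient $H_c/H'$. After shrinking $H'$, its values lift to $N^{H'}$. On $H'$-invariants, the shift by $\eta$ is the trace of multiplication by the element $\xi$ of (T). Hence this shift kills $H^j(H_c,-)$ for $j\ge1$. It also sends $H^0(H_c,N^{[a,b)})$ into $P_L^{[a-\eta,b-\eta)}$.

Since $\Gamma_c\cong\mathbf Z_p$, Hochschild–Serre gives exact sequences
$$0\to H^1(\Gamma_c,H^{i-1}(H_c,-))\to H^i(G_K,-)\to H^i(H_c,-).$$
A first shift by $\eta$ moves any class into the left-hand term. If $i\ge2$, a second shift by $\eta$ kills it.

If $i=1$, the second shift moves it into the image of $H^1(\Gamma_c,P_L^{[a-2\eta,b-2\eta)})$. This group is the cokernel of $\Delta$, so a further shift by $\epsilon/2+2\eta$ kills it. The total shift is less than $\epsilon$. $\square$

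## 4. Transfer to period rings

Let an open subgroup $G\subset G_K$ act by isometries on a valued module $M$. For rational $0<\delta\le1$, call $M$ *$\delta$-standard* if there are real numbers $(w_j)_{j\in J}$ and $G$-equivariant isomorphisms
$$M^{[a,a+\delta)}\cong\bigoplus_{j\in J}C^{[a-w_j,\,a-w_j+\delta)}\qquad(a\in\mathbf R)$$
commuting with shifts. Then $v(pm)\ge v(m)+\delta$. Taking cokernels of shifts shows that $M$ is also standard for every smaller $\delta$.

**Lemma 4.1.** *Every period ring is standard.*

*Proof.* The map $x\mapsto x^\sharp$ is equivariant, surjective and preserves valuations. Moreover
$$v((x+y)^\sharp-x^\sharp-y^\sharp)\ge\min(v(x),v(y))+1.$$
So it identifies $F^{[a,a+1)}$ with $C^{[a,a+1)}$.

In the other rings, $\sum p^k[x_k]$ has valuation $\min(v(x_k)+w_k)$. Here $w_k=k/r$ for $k\ge0$, and in $\widetilde{\mathbf B}^{[r',r]}$ we put $w_k=k/r'$ for $k<0$. Thus $w_{k+1}\ge w_k+1/r$. By homogeneity of the Witt polynomials,
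$$[x+y]-[x]-[y]=\sum_{j\ge1}p^j[z_j],\qquad v(z_j)\ge\min(v(x),v(y)).$$
So for $\delta\le\min(1,1/r)$, the map $(x_k)\mapsto\sum p^k[x_k]$ induces an additive bijection
$$\bigoplus_kF^{[a-w_k,\,a-w_k+\delta)}\to R^{[a,a+\delta)}.$$
It is equivariant and commutes with shifts. $\square$

**Proposition 4.2.** *Let $G=G_K$ and $\rho$ be as in §3, and let $M$ be $\delta$-standard.*

1. *For all small $\lambda>0$, every cocycle $z$ of positive degree with values in $\mathcal C^\lambda(M)$ is a coboundary $\partial y$ with $v_\lambda(y)\ge v_\lambda(z)-\delta/4$.*
2. *The union $\bigcup_{\lambda>0}\mathcal C^\lambda(M)^G$ is dense in $\mathcal C^0(M)^G$.*

*Proof.* Put $t=\delta/2$ and assume $\lambda\le t$. Mahler coefficients give
$$\mathcal C^\lambda(M)^{[a,a+t)}=\bigoplus_\alpha M^{[a+\lambda|\alpha|,\,a+\lambda|\alpha|+t)}.$$
In (1.2), a term with $|\beta|<|\alpha|$ has valuation at least
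$$a+\lambda|\beta|+\delta(|\alpha|-|\beta|)\ge a+\lambda|\alpha|+t.$$
It therefore vanishes in this quotient. Each remaining term is a shift multiplied by an element of $\mathbf Z_p$. The same holds for $C$. So there are $G$-equivariant isomorphisms, commuting with shifts,
$$\mathcal C^\lambda(M)^{[a,a+t)}\cong\bigoplus_j\mathcal C^\lambda(C)^{[a-w_j,\,a-w_j+t)}.$$

Take $\lambda$ small enough for Proposition 3.2 with $\epsilon=t/2$. If $v_\lambda(z)\ge a$, we obtain a locally constant cochain $y$ with
$$v_\lambda(y)\ge a-t/2,\qquad v_\lambda(z-\partial y)\ge a+t/2.$$
Iterating and summing proves (1).

For (2), let $f\in\mathcal C^0(M)^G$ and $b\in\mathbf R$. Choose a finite Mahler sum $f'$ with $v_0(f-f')\ge b+1$. Then $v_0(g*f'-f')\ge b+1$ for all $g$. For a fixed $\lambda_1>0$, the numbers $v_{\lambda_1}(g*f'-f')$ are bounded below. By (1.1), $v_\lambda(\partial f')\ge b$ for small $\lambda$.

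By (1), $\partial f'=\partial y$ with $v_\lambda(y)\ge b-1$. Then $f'-y\in\mathcal C^\lambda(M)^G$ and $v_0(f-(f'-y))\ge b-1$. $\square$

### Proof of Theorem A

Replacing $K$ by a finite subextension, assume $\Gamma=\Gamma_0$. Let $G=G_K$, and let $\rho:G\to\Gamma$ be the projection. Give $M=R\otimes_{R_\infty}W$ the valuation defined by a basis $(e_i)$ of $W$. Then $M^H=W$.

Let $R$ be $\delta$-standard. Choose an open normal $G'\subset G$ which fixes $\mu_{2p}$ and on which $v(ge_i-e_i)\ge\delta$ for all $i$. Then $M$ is $\delta$-standard for $G'$. So Proposition 4.2 applies to $G'$, for both $M$ and $R$. It remains to descend from $G'$ to $\Gamma$.

*Trace elements.* For every $\eta>0$ and open normal $H'\subset H$, there is $\xi\in R^{H'}$ with
$$\mathrm{Tr}_{H/H'}\xi=1,\qquad v(\xi)\ge-\eta.\tag{4.1}$$
For $C$ and $F$ this is almost purity, since $\widehat K_\infty$ is perfectoid [CG, Theorem 2.13]. For the other rings, take such an element $\bar\xi\in F^{H'}$ with $\eta<1/r$. Then $v(\mathrm{Tr}[\bar\xi]-1)\ge1/r-\eta>0$, and $\xi=[\bar\xi]/\mathrm{Tr}[\bar\xi]$ works.

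*From $G'$ to $G$.* Take $H'=H\cap G'$ in (4.1). Define $\tau_0\in\mathcal C^0(R)^{G'}$ by $\tau_0(\rho(g))=g(\xi)$ for $g\in G'$, and by $0$ outside $\rho(G')$. The function $\mathrm{Tr}_{G/G'}\tau_0$ is $G$-invariant and equals $1$ at the identity. So it is the constant $1$.

By Proposition 4.2(2), there is $\tau_1\in\mathcal C^\lambda(R)^{G'}$ with $v_0(\mathrm{Tr}\,\tau_1-1)>0$. By (1.1), $\mathrm{Tr}\,\tau_1$ is a unit of $\mathcal C^\lambda(R)$ for small $\lambda$. Then $\tau=\tau_1/\mathrm{Tr}\,\tau_1$ lies in $\mathcal C^\lambda(R)^{G'}$ and has trace $1$.

For $i\ge1$ and small $\lambda$, every $z\in H^i(G,\mathcal C^\lambda(M))$ now satisfies
$$z=\mathrm{cor}(\tau\cdot\mathrm{res}_{G'}z)=0.$$

If $f\in\mathcal C^\lambda(M)^{G'}$ approximates the orbit map of $w\in W$, then so does $\mathrm{Tr}(\tau f)\in\mathcal C^\lambda(M)^G=W^\lambda$. Hence $W^{\rm la}$ is dense. A small perturbation of $(e_i)$ is then a basis of locally analytic vectors, and (LA) proves part (1).

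*From $G$ to $\Gamma$.* Let $N'$ be a valued $R$-module with an isometric semilinear $H$-action. By (4.1), the shift by $\eta$ kills $H^i(H,N'^{[a,a+2\eta)})$ for $i\ge1$. Successive approximation gives $H^i(H,N')=0$.

Apply this to the modules of continuous functions $\Gamma^j\to N$, where $N=\mathcal C^\lambda(M)$. The projection $G\to\Gamma$ has a continuous section. The two spectral sequences of the double complex $\mathrm{Cont}(\Gamma^{j+1}\times G^{i+1},N)^G$ therefore give
$$H^i(\Gamma,N^H)=H^i(G,N).$$
Since $N^H=\mathcal C^\lambda(W)$, part (2) follows. $\square$

### Proof of Theorem B

Lifting Mahler coefficients by Teichmüller representatives shows that
$$0\to\mathcal C^\lambda(\widetilde{\mathbf A}_\infty^{(0,r]})\xrightarrow{p}\mathcal C^\lambda(\widetilde{\mathbf A}_\infty^{(0,r]})\to\mathcal C^\lambda(F_\infty)\to0\tag{4.2}$$
is strictly exact. By Theorem A(2), $\mathbf A^{\rm la}/p=F_\infty^{\rm la}$. An element with nonzero reduction is a unit in $\widetilde{\mathbf A}_\infty^\dagger$, hence in $\mathbf A^{\rm la}$ by (LA). This proves the first assertion.

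We use the following theorem [KL, Theorem 8.5.3]. The functor $T\mapsto\widetilde D(T)=(\widetilde{\mathbf A}^\dagger\otimes T)^H$ is an equivalence from finite free $\mathbf Z_p$-representations of $H$ to étale $\varphi$-modules over $\widetilde{\mathbf A}^\dagger_\infty$. Moreover $\widetilde{\mathbf A}^\dagger\otimes\widetilde D(T)=\widetilde{\mathbf A}^\dagger\otimes T$.

A basis of $\widetilde D(T)$ is thus a basis of $\widetilde{\mathbf A}^{(0,r]}\otimes T$ for small $r$. By Theorem A it can be chosen locally analytic. It remains so for smaller $r$, so by (LA) it is a basis of $D^{\rm la}(T)$.

Frobenius is an equivariant bijection
$$\varphi:\widetilde{\mathbf A}^{(0,r]}\to\widetilde{\mathbf A}^{(0,r/p]},\qquad v_{r/p}(\varphi x)=p\,v_r(x).\tag{4.3}$$
So it is bijective on $D^{\rm la}(T)$, which is therefore étale. We recover $T$ as $(\widetilde{\mathbf A}^\dagger\otimes D^{\rm la}(T))^{\varphi=1}$.

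Conversely, let $D$ be an étale $(\varphi,\Gamma)$-module over $\mathbf A^{\rm la}$. Then $T=(\widetilde{\mathbf A}^\dagger\otimes D)^{\varphi=1}$ is a continuous representation of $G_K$ with $\widetilde D(T)=\widetilde{\mathbf A}^\dagger_\infty\otimes D$. By (LA), $D^{\rm la}(T)=D$. $\square$

## 5. Lifting the field of norms

Let $d=\dim\Gamma$. Choose an open normal uniform subgroup $\Gamma_0$ inside inertia, and let $K_n$ be the fixed field of $\Gamma_0^{p^n}$. We use the following description of $E$ ([W]; [BR, §2.1]). Up to a harmless power of Frobenius, there is $0<c\le1$ such that
$$\mathcal O_E=\{x\in\mathcal O_F:(x^{1/p^{dn}})^\sharp\in\mathcal O_{K_n}+C^{\ge c}\text{ for all }n\}.\tag{5.1}$$
The condition for $n+1$ implies that for $n$, and $\Gamma$ acts faithfully on $E$. In particular,
$$v(gu-u)\ge cp^{dn}\qquad(g\in\Gamma_0^{p^n}).\tag{5.2}$$

We also use Taylor's formula. Let $h$ be a continuous automorphism of a local field $k'((\pi))$ which fixes $k'$, with $i(h)=v(h\pi/\pi-1)>0$. Then $v(hx/x-1)\ge i(h)$ for every $x\ne0$. If $dx\ne0$, then
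$$v(hx/x-1)=i(h)+c_x\quad\text{whenever }i(h)\text{ is large},\tag{5.3}$$
where $c_x$ is independent of $h$. Since $h^p-1=(h-1)^p$, we have $i(h^p)\ge p\,i(h)$.

### Existence when $d=1$

Now let $\gamma$ denote a generator of $\Gamma_0$. A vector $x$ is $\lambda$-analytic exactly when $v((\gamma-1)^nx)-\lambda n\to\infty$.

*Step 1. For each $\lambda>0$ there is $m$ with the following property. If $x\in\mathcal O_{F_\infty}$ and $v(\gamma^{p^n}x-x)\ge\lambda p^n$ for all large $n$, then $x^{p^m}\in E$.*

We follow [BR, §2.2], adjusting the constants to include $p=2$. Take $\lambda p^m\ge p^2$ and put $y=x^{p^{m-n}}$. For large $n$ and $g\in G_{K_n}$, we have $v(gy-y)\ge p^2$. Hence $v(gy^\sharp-y^\sharp)\ge3$. Ax's theorem [Ax] gives $z\in K_n$ with
$$v(y^\sharp-z)\ge3-p/(p-1)^2\ge1.$$
Now apply (5.1).

*Step 2. After shrinking $\Gamma_0$, there is $\lambda$ with $F_\infty^\lambda=E$.*

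The sequence $i(\gamma^{p^n})/p^n$ increases to a limit $\sigma$. This limit is finite, since otherwise Step 1 with $\lambda=1$ would apply to every $u^{1/p^j}$.

Replacing $\gamma$ by $\gamma^{p^n}$ multiplies $\sigma$ by $p^n$. So we may assume $i(\gamma)>\sigma/p$. Fix $\lambda$ with $\sigma/p<\lambda<i(\gamma)$. Then $E\subset F_\infty^\lambda$.

Conversely, let $x\in F_\infty^\lambda$. Multiplying by a power of $u$, assume $x$ is integral. By Step 1, there is a least $m\ge0$ with $x^{p^m}\in E$. If $m\ge1$, this element of $E$ has nonzero differential. Then (5.3) gives
$$v(\gamma^{p^n}x-x)\le\sigma p^{n-1}+O(1),$$
contradicting $\lambda>\sigma/p$.

*Step 3. Construction of the lift.*

Put $S=\bigcup_r(\widetilde{\mathbf A}_\infty^{(0,r]})^\lambda$, the union being over small $r$. This ring is stable under $\varphi$ by (4.3). It is stable under $\Gamma$, because changing the generator $\gamma$ multiplies $\gamma-1$ by a unit of $\mathbf Z_p[[\Gamma_0]]$. Also $S\cap p\mathrm W(F)=pS$.

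By (4.3), $\varphi^m$ identifies $\mathcal C^{\lambda/p^m}(\widetilde{\mathbf A}_\infty^{(0,1]})$ with $\mathcal C^\lambda(\widetilde{\mathbf A}_\infty^{(0,p^{-m}]})$. By Theorem A(2), the latter has vanishing $H^1(\Gamma_0,-)$ for large $m$. So (4.2) and Step 2 give $S/pS=E$. The $p$-adic completion $\mathbf A\subset\mathrm W(F_\infty)$ of $S$ is therefore a lift of $E$.

*Step 4. Overconvergence.*

Choose $X\in S$ lifting $u$. For $y\in\widetilde{\mathbf A}^\dagger$, the number $v_r(y)$ increases to $v(\bar y)$ as $r\to0$. So for small $r$,
$$v_r(X-[u])>v(u),\qquad v_r((\gamma-1)^nX)>v(u)+\lambda n\quad(n\ge1).$$
For the second inequality, $X\in S$ handles all but finitely many $n$, and $\lambda<i(\gamma)$ handles the rest.

Thus $X$ is a unit with $v_r(X^{\pm1})=\pm v(u)$. Its orbit map is $X(1+f)$ with $v_\lambda(f)>0$. The orbit map of $X^n$ therefore has $v_\lambda\ge nv(u)$ for all $n\in\mathbf Z$. Every series defining an element of $\mathbf A^\dagger$ thus converges in $(\widetilde{\mathbf A}_\infty^{(0,r]})^\lambda$ for small $r$. Hence $\mathbf A^\dagger\subset S$.

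For $y=\sum c_nu^n\in E$, put $s(y)=\sum[c_n]X^n$, so that $v_r(s(y))\ge v(y)$. Given $x=x_0\in S$, define $x_{j+1}=(x_j-s(\bar x_j))/p\in S$. For small $r$, induction gives
$$v(\bar x_j)\ge v_r(x_j)\ge v_r(x)-j/r.$$
So $x=\sum_jp^js(\bar x_j)=\sum_na_nX^n$, with convergence for every $r'<r$, and
$$v(a_n)/r+nv(u)\ge v_r(x).$$
This proves $S=\mathbf A^\dagger$.

*Step 5. Representations.*

We have $(\gamma-1)^{p^j}\equiv\gamma^{p^j}-1\pmod p$. So a vector analytic for $\Gamma_0^{p^j}$ is $\lambda'$-analytic for $\Gamma_0$, for some $\lambda'>0$. By (4.3), $\mathbf A^{\rm la}=\bigcup_m\varphi^{-m}(S)$.

Let $D$ be an étale $(\varphi,\Gamma)$-module over $\mathbf A^{\rm la}$. Applying a power of $\varphi$ to a basis, we may assume that the Frobenius matrix $P$ lies in $\mathrm{GL}_n(S)$.

Suppose a matrix $Y$ over $\mathbf A^{\rm la}$ satisfies $Y=P_1\varphi(Y)P_2^{-1}$, with $P_1,P_2$ invertible over $S$. If its entries lie in $\varphi^{-m}(S)$ with $m\ge1$, the equation puts them in $\varphi^{-m+1}(S)$. So they lie in $S$.

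This applies to $\mathrm{Mat}(g)=P\varphi(\mathrm{Mat}(g))g(P)^{-1}$, and to matrices of morphisms. Base change from $S$ to $\mathbf A^{\rm la}$ is therefore an equivalence on étale $(\varphi,\Gamma)$-modules. Theorem B gives the last assertion of Theorem C.

### A lift forces $d=1$

We use the divided Frobenius on differentials, as in Deligne–Illusie [DI]. Yuan [Y] uses the same invariant for the false Tate extension.

Suppose a lift is given. For $x\in E$ with lift $\tilde x$, put
$$\zeta(x)=x^{p-1}dx+d\Big(\frac{\varphi(\tilde x)-\tilde x^p}{p}\bmod p\Big)\in\Omega^1_E=E\,du.$$
Changing $\tilde x$ changes the bracket by a $p$-th power, so $\zeta$ is well defined. It is additive and satisfies $\zeta(xy)=x^p\zeta(y)+y^p\zeta(x)$. Hence $\Phi(a\,dx)=a^p\zeta(x)$ defines a $\Gamma$-equivariant section of the Cartier operator.

Write $\Phi(du)=\beta\,du$, so that $\beta\ne0$. Let $E'=E(a)$, where $a^{p-1}\beta=1$. This is a separable extension, and $\Phi$ extends to $\Omega^1_{E'}$. The form $\omega=a\,du$ is fixed by $\Phi$, hence by the Cartier operator. By Cartier's theorem, $\omega=dq/q$ for some $q\in E'^\times$.

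Take $g\ne1$ in $\Gamma_0$ and extend it to $E^{\rm sep}$. It preserves the set $\mathbf F_p\omega$ of $\Phi$-fixed forms, and so preserves $E'$. Replacing $g$ by a power, assume that it fixes $\omega$ and the residue field of $E'$, and that $i(g)>0$ on $E'$. The numbers $j_n=i(g^{p^n})$ are finite and tend to infinity.

Put $h=g^{p^n}$ with $n$ large. Since $h$ fixes $dq/q$, we have $h(q)/q\in E'^p$. So $h-1$ preserves $qE'^p$. For nonzero $z\in E'^p$,
$$v(hz/z-1)\ge pj_n>j_n+c_q=v(hq/q-1).$$
Thus $h-1$ raises valuations on $qE'^p$ by exactly $j_n+c_q$. Applying $h^p-1=(h-1)^p$ to $q$ gives
$$j_{n+1}+c_q=p(j_n+c_q).$$
So $j_n=O(p^n)$. Since $du\ne0$ on $E'$, (5.3) gives $v(g^{p^n}u-u)=O(p^n)$. Comparing with (5.2) forces $d=1$. This completes the proof of Theorem C. $\square$

## 6. The anticyclotomic case

This section is not used above. It explains the conflict with [Py2].

Let $K=\mathbf Q_{p^2}$, and let $\mathbb G$ be the reduction of the Lubin–Tate group of $(K,p)$. It has height $2$, and its $p^2$-Frobenius is $[p]$. Its deformation space is an open unit disc, with a coordinate $X$ and an action of $\mathcal O_K^\times/\mathbf Z_p^\times$.

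Near the boundary, the universal deformation has a canonical subgroup of order $p^2$ [Ka, Chapter 3]. The quotient by this subgroup is again a deformation of $\mathbb G$. This defines an overconvergent substitution $s(X)\equiv X^{p^2}\pmod p$ commuting with the group action.

The Gross–Hopkins period map $\pi$ is a nonconstant quotient of two analytic functions on the disc. It takes the same value on deformations related by an isogeny lifting $[p]$ [GH, §23]. Therefore
$$\pi\circ s=\pi.$$

So the fraction field of the Robba ring has nonconstant $s$-invariants. This is a counterexample to [B22, Conjecture 3.1], a special case of which is the final step of the argument in [Py2]. In a coordinate adapted to $\mathcal O_K^\times$, the zeros and poles of $\pi$ are Gross's canonical and quasi-canonical lifts [G]. These generate the anticyclotomic tower, up to a finite extension.
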